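\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{intthm}{Theorem}
\renewcommand{\theintthm}{\Alph{intthm}}
\theoremstyle{definition}
\newtheorem{defi}[lemma]{Definition}
\newtheorem{rem}[lemma]{Remark}

\newcommand{\mr}{\mathrm}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\HH}{\mathcal{H}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\divi}{div}

\title[Opers and the moduli space of mod $p$ local systems]{Opers in the reduction of the moduli space of curves with a rank two mod $p$ local system}
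\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Nilpotent opers in characteristic $p$ are the starting point of $p$-adic Teichm\"uller theory. We show that they appear in the reduction of a classical finite covering of the moduli space of curves. Let $p\ge5$. On a $p$-adic curve of genus $g\ge2$ with general good reduction, every irreducible rank two $\Fp$-local system is potentially \'etale or Barsotti--Tate over the smooth model. It therefore has an Euler number $e$. As for real local systems, $0\le e\le g-1$, and the maximum is attained exactly by the local systems attached to nilpotent admissible opers. We deduce that the moduli space of curves with such a local system has generically smooth reduction at $p$, with one nonempty piece for each $e$. The exceptional curves are described by Miura opers.
\end{abstract}

\maketitle
\tableofcontents

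\section{Introduction}

\subsection{Opers and real local systems}

Let $\Sigma_g$ be a closed oriented surface of genus $g\ge 2$. A representation $\pi_1(\Sigma_g)\to \mr{SL}_2(\mathbb R)$ has an Euler number $e$, and J. Milnor proved that $|e|\le g-1$ (cf.~\cite{Mil}). By a theorem of W. Goldman, equality holds exactly for Fuchsian representations (cf.~\cite{Gol}). These are the monodromies of the $\mr{PGL}_2$-opers which uniformize Riemann surfaces. N. Hitchin described the representations with Euler number $e>0$ by means of a line bundle of degree $e$ and a Kodaira--Spencer map with $2g-2-2e$ zeros (cf.~\cite{Hit}). Thus uniformizing opers are singled out among \emph{all} real local systems by one integer.

\subsection{Opers in positive characteristic}

In S. Mochizuki's $p$-adic Teichm\"uller theory (cf.~\cite{Moc}, and also \cite{LSYZ}), the uniformizing opers are replaced by \emph{nilpotent admissible} $\mr{PGL}_2$-opers in characteristic $p$, i.e., those whose $p$-curvature is nilpotent and nowhere zero. If such an oper is ordinary, it determines a lifting of the curve and a $p$-adic local system on that lifting. The construction goes from opers to special local systems on special curves. It does not say what an arbitrary local system looks like.

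The case of genus one suggests where to look for such a statement. N. Karube and Y. Wakabayashi described the moduli spaces of dormant opers and dormant Miura opers on elliptic curves (cf.~\cite{KaWa}). Over the ordinary locus these spaces are trivialized by the covering of Frobenius-invariant differentials, which is the Igusa curve, and their sheets meet at the supersingular points. Igusa curves, in turn, are the components of the reduction of the modular curve of level $p$ (cf.~\cite{DeRa}, \cite{KaMa}). We ask the corresponding question in higher genus.

\begin{quote}
\emph{Which finite covering of $\M_g$ in characteristic zero has moduli spaces of opers in its reduction, and what else does that reduction contain?}
\end{quote}

We answer it, over a dense open substack of $\M_g\otimes\Fp$, for the covering which classifies rank two $\Fp$-local systems.

\subsection{Results of this paper I: Euler numbers of mod $p$ local systems}

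Let $k$ be an algebraically closed field of characteristic $p\ge5$, and $X$ a smooth proper curve of genus $g\geq 2$ over $k$. A nonzero section $\varphi$ of $\Omega_X^{\otimes(p-1)}$ is called \emph{logarithmic} (resp., \emph{exact}) if its $(p-1)$-th roots are logarithmic (resp., exact) $1$-forms. Away from its zeros, $\varphi$ defines a generic Miura $\mr{PGL}_2$-oper, which is dormant exactly when $\varphi$ is exact.

We call $X$ \emph{Cartier-general} if it has no exact $\varphi$, and no logarithmic $\varphi$ with a zero of order $>p$. Such curves form a dense open substack $\M_g^{\mr{gen}}$ of $\M_{g,k}$ (cf. Theorem \ref{Tgen}). For an elliptic curve, the same condition means that the curve is ordinary.

Write $W$ for the ring of Witt vectors of $k$, and let $K$ be a finite extension of $K_0:=W[1/p]$.

\begin{intthm}[cf. Theorem \ref{Text}, Corollary \ref{Cmax}]\label{TA}
Let $\X$ be a smooth proper curve over $\OO_K$ with Cartier-general special fiber $X$. Let $\LL$ be any irreducible rank two $\Fp$-local system on $\X_{\overline K}$.
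\begin{itemize}
\item[(i)] After a finite extension of $K$, $\LL$ is the generic fiber of a group scheme $\G$ over $\X$ which is either finite \'etale, or a truncated Barsotti--Tate group of dimension one with nonzero Kodaira--Spencer map on $X$. The restriction $\G|_X$ depends only on $\LL$.
\item[(ii)] The {\bf Euler number} $e(\LL):=\deg(\omega_{\G}|_X)$ satisfies
\[0\le e(\LL)\le g-1,\]
and it vanishes if and only if $\G$ is \'etale. If $e=e(\LL)>0$, then the Hasse invariant has $(p-1)e$ simple zeros, and the Kodaira--Spencer map has $2g-2-2e$ simple zeros at other points.
\item[(iii)] One has $e(\LL)=g-1$ if and only if the Dieudonn\'e module of $\G|_X$ is an oper. The $\mr{PGL}_2$-opers obtained in this way are exactly the nilpotent admissible opers on $X$.
\end{itemize}
\end{intthm}

No crystallinity or smallness condition is imposed on $\LL$, and $\X$ is an arbitrary lifting of $X$. Assertions (ii) and (iii) are $p$-adic counterparts of the theorems of Milnor and Goldman.

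\subsection{Results of this paper II: Reduction of the moduli space}

Let $\HH\to\M_{g,K_0}$ be the finite \'etale covering whose geometric fibers are the sets of isomorphism classes of irreducible rank two $\Fp$-local systems. Denote by $\overline\HH$ the normalization of $\M_{g,W}$ in $\HH$. Since $p$ divides the order of $\mr{GL}_2(\Fp)$, the usual good reduction theorem for Hurwitz spaces does not apply.

\begin{intthm}[cf. Theorem \ref{Tmod}]\label{TB}
The stack $\overline\HH$ is smooth over $W$ at every point above $\M_g^{\mr{gen}}$. The Euler number divides this part of its special fiber into open and closed substacks
\[\HH_0\sqcup\HH_1\sqcup\dots\sqcup\HH_{g-1},\]
each of which is finite and faithfully flat over $\M_g^{\mr{gen}}$. The projection $\HH_0\to\M_g^{\mr{gen}}$ is \'etale. For $e>0$, the differential of $\HH_e\to\M_g^{\mr{gen}}$ has constant rank $2g-2-2e$.
\end{intthm}

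The pieces with $e>0$ have a description in characteristic $p$ alone. Say that a logarithmic $\varphi$ is \emph{of type $e$} if it has $(p-1)e$ double zeros and the orders of its other zeros are divisible by $p-1$. Say that it is \emph{ordinary} if $v\mapsto\varphi v^p$ is bijective on $H^1(X,\T_X)$.

\begin{intthm}[cf. Theorem \ref{Tcount}]\label{TC}
Let $\X$ be as in Theorem \ref{TA}, and let $1\le e\le g-1$. There is a canonical surjection
\[
\left\{\begin{matrix}\text{irreducible $\LL$ on $\X_{\overline K}$}\\ \text{with $e(\LL)=e$}\end{matrix}\right\}\Big/\!\cong\ \ \longrightarrow\
\left\{\begin{matrix}\text{logarithmic $\varphi$ on $X$}\\ \text{of type $e$}\end{matrix}\right\}.
\]
The cardinality of each fiber is a multiple of $(p-1)^{2g}p^{\,g-1+2e}$, and it is equal to this number if $\varphi$ is ordinary. In particular, each nilpotent ordinary oper on $X$ comes from exactly $(p-1)^{2g}p^{3g-3}$ local systems.
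\end{intthm}

Smoothness also shows that ramified base fields can be avoided by moving the curve.

\begin{intthm}[cf. Corollary \ref{Creal}]\label{TD}
Take $k=\overline{\mathbb F}_p$, and fix an embedding $\overline K_0\hookrightarrow\mathbb C$. Let $\rho:\pi_1(\Sigma_g)\to\mr{GL}_2(\Fp)$ be irreducible. Then there are a smooth proper curve $\X$ over $W$, a finite flat group scheme $\G$ over $\X$, and an orientation-preserving homeomorphism $\Sigma_g\cong\X(\mathbb C)$ such that $\G$ has monodromy $\rho$.
\end{intthm}

We add some remarks on earlier work. The differentials $\varphi$ go back to Y. Ihara (cf.~\cite{Iha}), and they are equivalent to the \emph{deformation data} of the theory of bad reduction of coverings (cf.~\cite{Ray}, \cite{Wew1}). For coverings of $\mathbb P^1$ branched at three points, S. Wewers showed that these data are logarithmic and have restricted zeros. He also developed their deformation theory (cf.~\cite{Wew2}), of which the computation in Theorem \ref{Tgen} is an elementary variant. I. Bouw and Wewers identified logarithmic data with nilpotent opers, and determined the reduction of three-point coverings with group $\mr{SL}_2(\Fp)$ (cf.~\cite{BoWe1}, \cite{BoWe2}). These are the closest precedents of Theorem \ref{TA}.

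Recently, W. Chen applied stable reduction in type $(g,r)=(1,1)$ to Nielsen orbits (cf.~\cite{Che}). Integral moduli of cyclic coverings of degree $p$ are constructed in \cite{AbRo}. The idea of moving the curve in order to lift a group scheme appears, for $p$-divisible groups with bijective Kodaira--Spencer map, in \cite{Moc} and \cite{Xia}.

Our results are limited to rank two, coefficients in $\Fp$, and unpointed curves. We do not determine the irreducible components of $\HH_e$, or the structure of $\overline\HH$ over the exceptional curves. The generic \'etaleness of dormant $G$-opers for arbitrary $G$, which \cite{KaWa} leaves open, is not addressed.

\subsection{Notation and Conventions}

We keep $p\ge5$, $g\ge2$, $k$, $W$, $K_0$ as above. The letter $X$ denotes a smooth proper connected curve of genus $g$ over $k$, and $C$ a smooth connected curve which need not be proper. Absolute Frobenius morphisms are written $\mr{Fr}$, and $m^{(p)}$ is the pull-back of a section $m$ by $\mr{Fr}$.

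A {\bf local system} has coefficients in $\Fp$ and, unless stated otherwise, rank two. A {\bf group} is a commutative finite locally free group scheme of order $p^2$ killed by $p$. A $\mathbf{BT_1}$ is a group whose geometric fibers of characteristic $p$ are truncated Barsotti--Tate groups of level one and dimension one. In characteristic $p$, a $\mr{BT}_1$ has a line bundle $\omega_\G$ of invariant differentials and a {\bf Hasse invariant}, which is the section of $\omega_\G^{\otimes(p-1)}$ induced by the Verschiebung.

\section{Miura opers and Cartier-general curves}

This section deals with differentials of weight $p-1$ in characteristic $p$. Its goal is the density of Cartier-general curves (cf. Theorem \ref{Tgen}).

\subsection{Differentials and Miura opers}\label{SSdiff}

By a {\bf differential} on $C$, or on $\Spec k[\![t]\!]$, we mean a nonzero regular section $\varphi$ of $\Omega^{\otimes(p-1)}$. Write $\varphi=a\,(dt)^{p-1}$ and $\partial=d/dt$, and set
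\[c(\varphi):=\partial^{p-1}(1/a).\]
\'Etale locally away from the zeros, $\varphi=\theta^{p-1}$ for some $\theta=f\,dt$. Since $1/a=f/f^p$, we have $c(\varphi)=f^{-p}\partial^{p-1}f$. Hence the Cartier operator multiplies $\theta$ by $(-c(\varphi))^{1/p}$, and $c(\varphi)$ is independent of $t$. The same holds in families, by means of the relative Cartier operator. We call $\varphi$ {\bf logarithmic} if $c(\varphi)=-1$, and {\bf exact} if $c(\varphi)=0$. Note that $c(\lambda\varphi)=\lambda^{-1}c(\varphi)$ for $\lambda\in k^\times$.

Consider the flat bundle with basis $e_0,e_1$ and
\begin{equation}\label{Emiura}
\nabla e_0=0,\qquad \nabla e_1=\theta\otimes e_0 .
\end{equation}
The form $\theta$ is unique up to $\Fp^\times$. So the projectivization, with the lines spanned by $e_1$ and $e_0$, descends to a generic Miura $\mr{PGL}_2$-oper $\mathscr E_\varphi$ on the complement of $\divi\varphi$. Its $p$-curvature along $\partial$ sends $e_1$ to $c(\varphi)f^pe_0$. Thus $\mathscr E_\varphi$ is nilpotent, and it is dormant if and only if $\varphi$ is exact.

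We will use the following known results.

\begin{prop}\label{Pknown}
\begin{itemize}
\item[(i)] {\rm(cf.~\cite[\S4]{BoWe2})} Extending the oper underlying $\mathscr E_\varphi$ across the zeros of $\varphi$ gives a bijection between logarithmic differentials on $X$ with only double zeros and nilpotent admissible $\mr{PGL}_2$-opers on $X$.
\item[(ii)] {\rm(cf.~\cite[Chap.~II, \S3]{Moc})} In every genus $\ge2$, some smooth proper curve carries a nilpotent admissible $\mr{PGL}_2$-oper.
\end{itemize}
\end{prop}

A logarithmic differential $\varphi$ on $X$ is {\bf ordinary} if the $p$-linear map $\T_X\to\T_X$, $v\mapsto\varphi v^p$, is bijective on $H^1$. In the situation of (i), the $p$-curvature just computed shows that the square Hasse invariant of the oper is $\pm\varphi$. So our definition agrees with Mochizuki's.

\begin{lemma}\label{Lfin}
The logarithmic differentials on $X$, together with $0$, are the points of a finite $k$-scheme.
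\end{lemma}

\begin{proof}
They are the solutions of $a^p=-\partial^{p-1}(a^{p-1})$. Write $\varphi=\sum z_i\varphi_i$ in a basis of $H^0(X,\Omega^{\otimes(p-1)})$. The $\varphi_i^p$ are linearly independent, so the equation implies $z_i^p=P_i(z)$ for all $i$, with polynomials $P_i$ of degree $\le p-1$.
\end{proof}

\subsection{Local deformations}

The Lie derivative of $\varphi$ along a vector field $v=v(t)\partial$ satisfies
\begin{equation}\label{Elie}
\mathcal L_v\varphi/\varphi=v\,\partial a/a-\partial v=-a\,\partial(v/a).
\end{equation}

\begin{lemma}\label{Lloc}
\begin{itemize}
\item[(i)] Let $t$ be a uniformizer at a point, and $u$ an element of the local ring, or of its completion, with $\partial^{p-1}(u/a)=0$. Then $u=\mathcal L_v\varphi/\varphi$ for some $v$ with $\ord v\ge\ord u+1$.
\item[(ii)] Any two logarithmic differentials on $\Spec k[\![t]\!]$ with a double zero differ by an automorphism of $k[\![t]\!]$.
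\end{itemize}
\end{lemma}

\begin{proof}
(i) By assumption, $u/a=\sum_{j=0}^{p-2}t^jb_j^p$ with $b_j$ in the fraction field. The nonzero terms have distinct orders. Hence $v:=-a\sum_j t^{j+1}b_j^p/(j+1)$ has the required order, and \eqref{Elie} applies.

(ii) After rescaling $t$, the two differentials satisfy $\varphi_1/\varphi_2=1+u$ with $n:=\ord u\ge1$. The function $u/a_1=1/a_2-1/a_1$ is killed by $\partial^{p-1}$. So $u=\mathcal L_v\varphi_1/\varphi_1$ with $\ord v\ge n+1$. The substitution $t\mapsto t-v$ carries $\varphi_1$ to $\varphi_1(1-u+O(t^{2n}))=\varphi_2(1+O(t^{2n}))$. Iterating, we obtain the automorphism as a limit.
\end{proof}

\subsection{Cartier-general curves}

\begin{defi}
The curve $X$ is {\bf Cartier-general} if it has no exact differential, and all zeros of all its logarithmic differentials have order $\le p$.
\end{defi}

\begin{thm}\label{Tgen}
Cartier-general curves form a dense open substack $\M_g^{\mr{gen}}$ of $\M_{g,k}$.
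\end{thm}

\begin{proof}
Consider the projective bundle over $\M_{g,k}$ of differentials up to scalars. Each of the following conditions is closed in it: $c(\varphi)=0$; $c(\varphi)$ is constant, i.e., $\partial^{p-1}(a^{p-1})$ is proportional to $a^p$; and $\varphi$ has a zero of order $>p$. A nonzero constant $c(\varphi)$ can be scaled to $-1$. Openness therefore follows from properness.

Now fix $c\in\{0,-1\}$ and positive integers $m_1,\dots,m_r$ with sum $(p-1)(2g-2)$. Let $\mathcal S$ be the stack of curves with $r$ distinct points $x_i$ and a differential $\varphi$ such that $\divi\varphi=\sum m_ix_i$ and $c(\varphi)=c$. We compute its tangent space at a point.

A first-order deformation of the pointed curve is locally trivial. In a local trivialization, the differential becomes $\varphi(1+\epsilon u)$, where $u$ is regular and $\partial^{p-1}(u/a)=0$. By Lemma \ref{Lloc} (i), a vector field vanishing at the marked points removes $u$ locally. So the whole deformation is locally trivial, and the tangent space is $H^1(X,\mathcal K)$, where
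\[\mathcal K:=\{v\in\T_X(-\textstyle\sum x_i)\mid \mathcal L_v\varphi=0\}.\]
By \eqref{Elie}, $\mathcal L_v\varphi=0$ means that $v=\varphi w^p$ for a rational vector field $w$. The condition at $x_i$ reads $m_i+p\ord_{x_i}w\ge1$. Hence $w\mapsto\varphi w^p$ is a $p$-linear bijection
\[\T_X\Big(\sum_i\Big\lfloor\frac{m_i-1}{p}\Big\rfloor x_i\Big)\xrightarrow{\ \sim\ }\mathcal K .\]
This line bundle has negative degree, because $\sum m_i<p(2g-2)$. By Riemann--Roch,
\[\dim\mathcal S\le 3g-3-\sum_i\Big\lfloor\frac{m_i-1}{p}\Big\rfloor .\]
If some $m_i>p$, then $\dim\mathcal S<3g-3$. If $c=0$, then scaling $\varphi$ shows that the fibers of $\mathcal S\to\M_{g,k}$ have positive dimension at every point. In both cases $\mathcal S$ does not dominate $\M_{g,k}$. There are finitely many choices of $(m_i)$, so the assertion follows.
\end{proof}

\begin{rem}
On an elliptic curve, $\varphi=\delta^{p-1}$ for an invariant form $\delta$. Then $\mathscr E_\varphi$ is the Miura oper with parameter $0$ in \cite{KaWa}. It is dormant precisely when the curve is supersingular, and it is then the point at which the sheets of their moduli space meet.
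\end{rem}

\section{Group schemes on curves in characteristic $p$}

In this section, we attach a logarithmic differential to a generically ordinary group and compute its zeros. We then classify the $\mr{BT}_1$'s which occur in Theorem \ref{TA}.

\subsection{Ordinary groups}\label{SSord}

A group is {\bf ordinary} if it is an extension
\[0\to\Lambda_1\otimes\mu_p\to\G\to\Lambda_0\to0,\]
where $\Lambda_0,\Lambda_1$ are local systems of rank one. If $p$ is nilpotent on the base, this can be checked on geometric fibers. Over a henselian local ring of residue characteristic $p$, it can be checked on the closed fiber.

Such an extension amounts to a torsor under $\Lambda\otimes\mu_p$, where $\Lambda:=\Lambda_1\otimes\Lambda_0^{-1}$. \'Etale locally, the torsor is given by $y^p=q$ for a unit $q$, and
\begin{equation}\label{Ekum}
\G=\coprod_{j=0}^{p-1}\{y^p=q^j\}.
\end{equation}
The product of $(y,j)$ and $(y',j')$ is $(yy',j+j')$ if $j+j'<p$, and $(yy'/q,\,j+j'-p)$ otherwise.

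On a smooth curve in characteristic $p$, or a family of such curves, the forms $\dlog q$ glue to a section $\theta_\G$ of $\Omega\otimes\Lambda$. We put $\varphi_\G:=\theta_\G^{p-1}$.

Over $C$, or over $k(\!(t)\!)$, the functor
\begin{equation}\label{Etriple}
\G\mapsto(\Lambda_0,\Lambda_1,\theta_\G)
\end{equation}
is an equivalence from the groupoid of ordinary groups to the groupoid of triples with $\theta$ locally logarithmic. Indeed, the sequence $1\to\OO^\times\xrightarrow{p}\OO^\times\xrightarrow{\dlog}\Omega$ is exact on the \'etale site. If $\theta\neq0$, then $\theta^{p-1}$ determines $(\Lambda,\theta)$ up to unique isomorphism. In that case $\mr{Aut}(\G)=\Fp^\times$.

\subsection{Dieudonn\'e modules}

Let $\G$ be a group over $C$. We recall the following from \cite[\S\S3.3, 4.2, 4.3]{BBM}. The Dieudonn\'e crystal of $\G$ gives a rank two vector bundle $D$ with a connection $\nabla$ and horizontal maps
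\[F:\mr{Fr}^*D\to D,\qquad V:D\to\mr{Fr}^*D,\qquad FV=0,\quad VF=0.\]
These data commute with base change. At a closed point they give the classical Dieudonn\'e module, up to a Frobenius twist. For a $\mr{BT}_1$, there is an exact sequence $0\to\omega_\G\to D\to\Lie(\G^\vee)\to0$, and $\mr{Ker}\,F=\mr{Im}\,V=\mr{Fr}^*\omega_\G$. Moreover, the functor $\G\mapsto(D,\nabla,F,V)$ is fully faithful (cf.~\cite[\S4.1]{BeMe}).

Suppose that $\G$ is generically ordinary. Let $L\subset D$ be the line subbundle which generically equals $\omega_\G$. Then $F$, $V$, $\nabla$ induce linear maps
\[h_F:\mr{Fr}^*(D/L)\to D/L,\qquad h_V:L\to\mr{Fr}^*L,\qquad \kappa:L\to\Omega\otimes D/L .\]
We call $\kappa$ the {\bf Kodaira--Spencer map}. For a $\mr{BT}_1$, $h_V$ is the Hasse invariant.

\begin{prop}\label{Pzero}
Let $\G$ be a generically ordinary group over $C$, and $x\in C(k)$.
\begin{itemize}
\item[(i)] One has $\varphi_\G=h_Fh_V\kappa^{p-1}$. In particular, $\varphi_\G$ is regular on $C$. If it is nonzero, then $\mathbb P(D)$ with the line $L$ is generically the oper underlying $\mathscr E_{\varphi_\G}$.
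\item[(ii)] If the fiber $\G_x$ is isomorphic to its Cartier dual and $\ord_x\varphi_\G<2p$, then $\G_x$ is a $\mr{BT}_1$.
\item[(iii)] Let $\G$ be a $\mr{BT}_1$. Then $\divi h_F=\divi h_V$, and a zero $x$ of $h_V$ is simple if and only if $\kappa(x)\ne0$. At a simple zero, the local monodromy of $\Lambda_0^{-1}$ is the character $\varepsilon$ of order $p-1$ defined by $t^{-1/(p-1)}$, for a uniformizer $t$.
\item[(iv)] Let $\G$ be a $\mr{BT}_1$ over $X$ with $\kappa\neq0$, and put $e:=\deg\omega_\G$. Then $\deg(D/L)=-e$, $\deg\divi h_V=(p-1)e$, and $\deg\divi\kappa=2g-2-2e$.
\end{itemize}
\end{prop}

\begin{proof}
(i) It suffices to work over the complete local ring at one ordinary point. There $\G$ has the form \eqref{Ekum} with $q\equiv1$ modulo the maximal ideal. So it is the $p$-torsion of a deformation of an ordinary elliptic curve, with Serre--Tate parameter $q^{\pm1}$. By \cite[\S\S3.7, 4]{Kat}, $D$ then has a basis $e_0,e_1$ with $e_1\in L$ and
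\[F(e_0^{(p)})=e_0,\quad V(e_1)=e_1^{(p)},\quad \nabla e_0=0,\quad\nabla e_1=\pm\dlog q\otimes e_0 .\]
Both assertions follow.

(ii) The maps $F(x)$ and $V(x)$ have rank at most one, and their ranks are equal by self-duality. If both ranks are one, then $\mr{Ker}\,F(x)=\mr{Im}\,V(x)$ and $\mr{Ker}\,V(x)=\mr{Im}\,F(x)$, so $\G_x$ is a $\mr{BT}_1$.

Suppose that both maps vanish at $x$. The matrix $P$ of a horizontal map satisfies $\ord\partial P\ge\ord P$, so $p$ divides $\ord P$. Hence $h_F$ and $h_V$ both vanish to order $\ge p$. This contradicts (i).

(iii) Now $N:=\mr{Im}\,F=\mr{Ker}\,V$ is a line subbundle, and
\begin{equation}\label{Ezip}
F:\mr{Fr}^*(D/L)\xrightarrow{\sim}N,\qquad V:D/N\xrightarrow{\sim}\mr{Fr}^*L .
\end{equation}
Thus both divisors equal the divisor of $L\otimes N\to\det D$.

Let $l,m$ be a local basis of $D$ with $l\in L$. The horizontal section $F(m^{(p)})=ul+h_Fm$ generates $N$. If $h_F(x)=0$, then $u(x)\ne0$, and horizontality gives $(\partial h_F)(x)=-u(x)\kappa(x)$. This proves the criterion for a simple zero. Finally, on the ordinary locus $\Lambda_0^{-1}$ is the sheaf of Frobenius-fixed sections of $\Lie(\G^\vee)=D/L$. Its nonzero sections are the $sm$ with $s^{p-1}h_F=1$.

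(iv) By \eqref{Ezip}, $\mr{Fr}^*\det D\cong\det D$. So $\deg D=0$, and the formulas follow.
\end{proof}

\subsection{Transverse Barsotti--Tate groups}

\begin{defi}
A $\mr{BT}_1$ over $X$ is {\bf transverse} if the zero scheme of its Hasse invariant is finite, reduced, and nonempty. Its {\bf degree} is $\deg\omega_\G$.
\end{defi}

By Proposition \ref{Pzero}, a transverse $\mr{BT}_1$ has $\kappa\ne0$ and degree $e\in\{1,\dots,g-1\}$. Moreover, $\varphi_\G$ is a logarithmic differential {\bf of type $e$}, i.e., it has $(p-1)e$ double zeros and the orders of its other zeros are divisible by $p-1$. Since $p\geq5$, the double zeros are exactly the non-ordinary points.

\begin{lemma}\label{Luniq}
An isomorphism between two transverse $\mr{BT}_1$'s over a dense open subset of $X$ extends to $X$.
\end{lemma}

\begin{proof}
The non-ordinary points are the points where $\Lambda_0$ ramifies, so they agree for the two groups. By \eqref{Etriple}, the isomorphism extends over the ordinary points.

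At a non-ordinary point, $L$ is generated by any rational section $l$ such that $V(l)/l^{(p)}$ has order one, and this condition determines $l$ up to a unit. Also, $D$ is spanned there by $l$ and $\nabla_\partial l$, because $\kappa$ does not vanish. So the isomorphism of Dieudonn\'e modules extends, and we conclude by full faithfulness.
\end{proof}

\begin{prop}\label{Pclass}
Let $1\le e\le g-1$. Each logarithmic differential of type $e$ on $X$ equals $\varphi_\G$ for exactly $(p-1)^{2g}$ isomorphism classes of transverse $\mr{BT}_1$'s $\G$.
\end{prop}

\begin{proof}
Let $S$ be the set of double zeros of the given $\varphi$. Over $X\setminus S$, the $(p-1)$-th roots of $\varphi$ define a pair $(\Lambda,\theta)$ as in \S\ref{SSord}. Since $p-1$ divides $\sharp S$, the line bundle $\OO(S)$ has a $(p-1)$-th root. Hence there is a rank one local system $\Lambda_0$ on $X\setminus S$ with monodromy $\varepsilon^{-1}$ at each point of $S$. The choices of $\Lambda_0$ form a torsor under $H^1(X,\Fp^\times)$, which has order $(p-1)^{2g}$.

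By \eqref{Etriple}, each choice defines an ordinary group over $X\setminus S$. By Proposition \ref{Pzero} (iii), every transverse $\G$ with $\varphi_\G=\varphi$ restricts to one of these groups. By Lemma \ref{Luniq}, each of them has at most one transverse extension.

It remains to construct the extension at $x\in S$. Consider the $p$-torsion of the universal deformation over $k[\![t]\!]$ of a supersingular elliptic curve. Its Hasse invariant has a simple zero (cf.~\cite[\S12.4]{KaMa}), so its differential has a double zero. By Lemma \ref{Lloc} (ii), we can transport it to a $\mr{BT}_1$ over $\widehat\OO_{X,x}$ with differential $\varphi$. By \eqref{Etriple}, this is isomorphic to our group over the punctured disc. Its coordinate ring is a lattice stable under the Hopf algebra structure, and gluing in this lattice gives the extension.
\end{proof}

\section{Extension of local systems over the smooth model}

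Let $\X$ be a smooth proper curve over $\OO_K$ with special fiber $X$. We first extend an arbitrary local system to a group over $\X$. We then use the two previous sections to show that this group is \'etale or a $\mr{BT}_1$ when $X$ is Cartier-general.

\subsection{The canonical extension}\label{SScan}

Let $\LL$ be a local system on $\X_K$, regarded as a finite \'etale group scheme. Enlarge $K$ so that it contains a primitive $p$-th root of unity $\zeta$. By Epp's theorem (cf.~\cite{Epp}), we may also assume that the covering which trivializes $\LL$ has ramification index one over the generic point $\eta$ of $X$.

Let $A$ be the strict henselization of $\OO_{\X,\eta}$, with fraction field $E$ and valuation $\nu$. A uniformizer $\pi$ of $K$ is a uniformizer of $A$. Let $E'/E$ be the splitting field of $\LL$. Its Galois group is a $p$-subgroup of $\mr{GL}_2(\Fp)$. If this group is trivial, then $\LL$ extends to an \'etale group over $\X$, by purity of the branch locus.

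Otherwise $[E':E]=p$, and $\LL_E$ has the form \eqref{Ekum} with $E'=E(q^{1/p})$. We recall the standard normalization of $q$ modulo $p$-th powers (cf.~\cite{Ray}, \cite{Wew1}). There are two cases:
\begin{itemize}
\item[(M)] $q$ is a unit whose residue is not a $p$-th power. We put $\lambda:=1$.
\item[(A)] $q=1+\lambda^pu$, where $\lambda\in\OO_K$, $0<\nu(\lambda)<\nu(\zeta-1)$, and the residue $\bar u$ of $u\in A$ is not a $p$-th power.
\end{itemize}
Indeed, $q$ may be taken to be a unit, since the ramification index is one. If (M) fails, choose $q$ with $\nu(q-1)$ maximal. This value is positive. It is less than $p\,\nu(\zeta-1)$ because $A$ is strictly henselian, and it is a multiple of $p\,\nu(\pi)$ because the ramification index is one. Maximality then gives (A).

Put $y=1+\lambda x$. The $A$-algebra
\begin{equation}\label{Elattice}
\prod_{j=0}^{p-1}A[x]\Big/\Big(\frac{(1+\lambda x)^p-q^j}{\lambda^p}\Big)
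\end{equation}
is a lattice in the coordinate ring of $\LL_E$. It is a Hopf algebra, since $(yy'-1)/\lambda$ and $(q^{-1}-1)/\lambda$ are integral.

This lattice is intrinsic to $\LL_E$. For $j\ne0$, the defining polynomial is irreducible modulo $\pi$, so the $j$-th factor is the integral closure of $A$ in $E'$. Its different is $(p\lambda^{1-p})$, which determines $\nu(\lambda)$. The factor $j=0$ corresponds to the unique Galois-stable line. It is generated by $(y-1)/\lambda$, for any isomorphism $y$ of this line with $\mu_p$.

Hence the lattice descends to $\OO_{\X,\eta}$. Together with the coordinate ring of $\LL$, it defines a reflexive sheaf on the regular surface $\X$, and such a sheaf is locally free. The Hopf algebra structure extends by normality. We obtain a group $\G$ over $\X$ with generic fiber $\LL$, which we call the {\bf canonical extension}.

Call a group over $\X$ {\bf nondegenerate} if its restriction to $X$ is generically ordinary with $\theta\ne0$ (equivalently, $\kappa\neq0$). The canonical extension in case (M) is nondegenerate.

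\begin{lemma}\label{Lmodel}
Suppose that each of two groups over $\X$ is \'etale or nondegenerate. Then every isomorphism between their generic fibers extends over $\X$.
\end{lemma}

\begin{proof}
We may enlarge $K$. Over $A$, a nondegenerate group has the form \eqref{Ekum} with $q$ as in (M). So its generic fiber is ramified at $\eta$, and the group is the canonical extension of that generic fiber. An \'etale group is the normalization of $\X$ in its generic fiber, which is unramified at $\eta$.
\end{proof}

\subsection{The additive case}

The following fact is familiar from the theory of stable reduction. We give a direct proof.

\begin{prop}\label{Padd}
In case {\rm(A)}, $(d\bar u)^{p-1}$ is an exact differential on $X$.
\end{prop}

\begin{proof}
An automorphism of $A$ over $\OO_{\X,\eta}$ sends $q$ to $q^nw^p$ for some integer $n$ prime to $p$ and some $w\in A$. Then $w\equiv1$ modulo $\lambda$, so $\bar u$ goes to $n\bar u$ plus a $p$-th power. Hence $(d\bar u)^{p-1}$ is a nonzero rational section on $X$, and $c((d\bar u)^{p-1})=0$. We must show that it has no poles.

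The local system $\det\LL$ is unramified at $\eta$, so it extends over $\X$. After passing to a finite \'etale covering of $\X$, we may assume that $\det\LL\cong\mu_p$ on $\X_K$. This gives an alternating pairing $b:\LL\times\LL\to\mu_p$. Over $E$, it is a prime-to-$p$ power of $((y,j),(y',j'))\mapsto y^{j'}y'^{-j}$. The function $(b-1)/\lambda$ on $\G\times_\X\G$ is regular over $\X_K$ and over $\eta$, hence everywhere.

Over the separable closure $k(X)^{\mr s}$, the reduction of \eqref{Elattice} is the subgroup
\[z^p=z,\qquad x^p=\bar uz\]
of $\mathbb G_a^2$, where $z$ is the function $j$. Let $M\subset\OO_{\G|_X}$ be the subbundle of primitive elements. It is closed under $p$-th powers. Its rank is at most two, because $\G$ has order $p^2$. So $x,z$ form a basis of $M$ over $k(X)^{\mr s}$. The reduction of $(b-1)/\lambda$ is a nonzero constant times $x\otimes z-z\otimes x$. Therefore $x\wedge z$ is a regular section of $\det M$.

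Equip $D':=\mr{Fr}^*M$ with its canonical connection, and let $L'$ be the kernel of the $p$-th power map $D'\to M$. Generically, $L'$ is spanned by $e_1:=x^{(p)}-\bar uz^{(p)}$, and $D'/L'$ is spanned by the class $e_0$ of $z^{(p)}$.

Fix a closed point, and extend its order function to $k(X)^{\mr s}$. From $z^p=z$ we get $\ord z\ge p\ord z$, so $\ord z\le0$. The regular map $D'/L'\to M$ sends $e_0$ to $z$, so $\ord e_0\le0$. Moreover,
\[\ord e_1+\ord e_0=p\ord(x\wedge z)\ge0 .\]
The regular linear map $L'\to\Omega\otimes D'/L'$ induced by the connection sends $e_1$ to $-d\bar u\otimes e_0$. It follows that
\[\ord d\bar u\ \ge\ \ord e_1-\ord e_0\ \ge\ -2\ord e_0\ \ge\ 0. \qedhere\]
\end{proof}

\subsection{Euler numbers}

\begin{thm}\label{Text}
Let $X$ be Cartier-general, and $\LL$ an irreducible local system on $\X_{\overline K}$. After a finite extension of $K$, $\LL$ extends to a group $\G$ over $\X$ such that $\G|_X$ is \'etale or a transverse $\mr{BT}_1$. The isomorphism class of $\G|_X$ depends only on $\LL$. In the second case, $\kappa$ has simple zeros, and none of them is a zero of the Hasse invariant.
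\end{thm}

\begin{proof}
Descend $\LL$ to a finite extension of $K$ and apply \S\ref{SScan}. Suppose that $\LL$ has no \'etale extension. Proposition \ref{Padd} excludes case (A), so the canonical extension $\G$ is nondegenerate.

Its Cartier dual $\G^\vee$ is also nondegenerate, since the dual of a non-split extension is non-split. The rank one local system $(\det\LL)^{-1}\otimes\mu_p$ is unramified at $\eta$, so it extends to a local system $\delta$ on $\X$. The groups $\G^\vee$ and $\G\otimes\delta$ have isomorphic generic fibers. By Lemma \ref{Lmodel}, they are isomorphic. In particular, each fiber $\G_x$, $x\in X(k)$, is self-dual.

By Proposition \ref{Pzero} (i), $\varphi_\G$ is a logarithmic differential on $X$. Its zeros therefore have order $\le p$. By Proposition \ref{Pzero} (ii), $\G$ is a $\mr{BT}_1$. At each point we now have
\[2\ord h_V+(p-1)\ord\kappa\le p .\]
Thus $\kappa$ has simple zeros, and $h_V$ does not vanish at them. By Proposition \ref{Pzero} (iii), the zeros of $h_V$ are simple.

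If $h_V$ had no zero, then $\G$ would be ordinary on every infinitesimal neighborhood of $X$. Its multiplicative part would algebraize by Grothendieck's existence theorem, and $\LL$ would be reducible. Hence $\G|_X$ is transverse. Uniqueness follows from Lemma \ref{Lmodel}.
\end{proof}

We call $\G|_X$ the {\bf reduction} of $\LL$. The {\bf Euler number} $e(\LL)$ is its degree in the transverse case, and $0$ in the \'etale case. Together with Proposition \ref{Pzero} (iv), the theorem proves Theorem \ref{TA} (i) and (ii). We also need a converse.

\begin{lemma}\label{Lirr}
If $\G$ is a group over $\X$ and $\G|_X$ is a transverse $\mr{BT}_1$, then $\G_{\overline K}$ is irreducible.
\end{lemma}

\begin{proof}
Suppose that, after enlarging $K$, the generic fiber has a subsystem of rank one. Over $E$, it must be the unique stable line $\mu_p$. The quotient is then unramified at $\eta$, so it extends over $\X$ by purity. Its restriction to $X$ extends $\Lambda_0$. But $\Lambda_0$ is ramified, by Proposition \ref{Pzero} (iii).
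\end{proof}

\section{Reduction of the moduli space}

In this section, we show that a curve together with a transverse $\mr{BT}_1$ has unobstructed deformations. The resulting deformation rings turn out to be the complete local rings of $\overline\HH$. This yields Theorems \ref{TB}--\ref{TD}.

\subsection{Lifting a curve together with a group}

Let $B'\to B$ be a surjection of Artin local $W$-algebras with residue field $k$, whose kernel $I$ is killed by the maximal ideal. By a theorem of Grothendieck, a $\mr{BT}_1$ on an affine scheme lifts to every nilpotent thickening (cf.~\cite[Th\'eor\`eme 4.4]{Ill}).

\begin{lemma}\label{Llift}
Let $U'$ be a smooth affine curve over $B'$ with special fiber $U$, and $\G$ an ordinary group over $U'\otimes B$. The isomorphism classes of liftings of $\G$ to $U'$ form a torsor under $I\otimes H^0(U,\OO\otimes\Lambda)$. For $v\in I\otimes H^0(U,\T)$, pull-back by the automorphism $\mr{id}+v$ of $U'$ acts as translation by $\theta_\G(v)$.
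\end{lemma}

\begin{proof}
The local systems $\Lambda_i$ lift uniquely. So two liftings differ by a $(\Lambda\otimes\mu_p)$-torsor with a trivialization modulo $I$.

Suppose first that $\Lambda$ is trivial. Since $U'$ is affine, such a torsor is given by $y^p=1+f$ with $f\in I\otimes H^0(U,\OO)$. The element $f$ is unique, because $(1+I\OO)^p=1$. Pull-back by $\mr{id}+v$ multiplies $q$ by $1+(\dlog q)(v)$.

The general case follows by descent from an $\Fp^\times$-covering which trivializes $\Lambda$. The automorphism groups involved are abelian and killed by $p$, so their higher $\Fp^\times$-cohomology vanishes.
\end{proof}

\begin{prop}\label{Plift}
Let $Y$ be a stable curve over $k$, with a $\mr{BT}_1$ $\G$ which is ordinary with $\theta_\G\ne0$ at each generic point. Let $(Y_B,\G_B)$ be a deformation over $B$, and $Y_{B'}$ a lifting of $Y_B$. Then $\G_B$ lifts to some lifting of $Y_B$ which is Zariski locally isomorphic to $Y_{B'}$.
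\end{prop}

\begin{proof}
Choose a smooth dense affine open $U_1\subset Y$ on which $\G$ is ordinary and $\theta_\G$ has no zero. Choose an affine open $U_2\supset Y\setminus U_1$. Lift $\G_B$ over both of the corresponding open subsets of $Y_{B'}$.

On $U_1\cap U_2$, the map $\theta_\G:\T\to\OO\otimes\Lambda$ is bijective. By Lemma \ref{Llift}, the two liftings become isomorphic there after pull-back by a suitable $\mr{id}+v$. Reglue the curve by this automorphism.
\end{proof}

\subsection{The universal deformation ring}

Let $R\cong W[\![t_1,\dots,t_{3g-3}]\!]$ be the universal deformation ring of $X$. In this subsection, $X$ need not be Cartier-general.

\begin{prop}\label{Pring}
Let $\G$ be a transverse $\mr{BT}_1$ of degree $e$ over $X$. Then $(X,\G)$ has a universal deformation ring $R_\G\cong W[\![s_1,\dots,s_{3g-3}]\!]$, which is finite and flat over $R$. The induced map on tangent spaces has rank $2g-2-2e$.
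\end{prop}

\begin{proof}
\emph{Step 1: Smoothness.} The sheaf of infinitesimal automorphisms of $\G$ is
\[\mathcal A:=\mathcal Hom(\G,\mathbb G_a)\otimes\Lie(\G)=\Lie(\G^\vee)\otimes\Lie(\G).\]
It is a line bundle of degree $-2e<0$. Since also $H^0(X,\T_X)=0$, the pair has no infinitesimal automorphisms. Its first-order deformations form a finite-dimensional space, because the pair consists of a proper curve, a vector bundle, and finitely many tensors. By Schlessinger's criterion, a universal ring $R_\G$ exists. By Proposition \ref{Plift}, it is a power series ring over $W$, say in $r$ variables.

\emph{Step 2: A lower bound for $r$.} The locally trivial deformations of $\G$ on the fixed curve form the space $H^1(X,\mathcal A)$, of dimension $g-1+2e$. It lies in the kernel of the tangent map.

Let $Z:=\divi\kappa$. It lies in the ordinary locus, and there it is the divisor of $\theta_\G$. Take an affine open $U\supset Z$ in that locus, and $v\in H^0(U,\T(Z))$. Then $\theta_\G(v)$ is regular, so it defines a first-order deformation of $\G|_U$. By Lemma \ref{Llift}, this deformation glues along $\mr{id}+\epsilon v$ to the trivial deformation over $X\setminus Z$.

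Hence the image of the tangent map contains the kernel of $H^1(X,\T)\to H^1(X,\T(Z))$. Since $\deg\T(Z)<0$, this kernel has dimension $\deg Z=2g-2-2e$. Adding the two dimensions, we get $r\ge3g-3$.

\emph{Step 3: Finiteness.} Suppose that $R_\G$ is not finite over $R$. Then there is a nonconstant local homomorphism $R_\G\otimes_Rk\to k[\![s]\!]$. It defines a deformation $\G'$ of $\G$ over $X\times\Spec k[\![s]\!]$, whose geometric generic fiber is again transverse. By Lemma \ref{Lfin}, the differential of that fiber is defined over $k$. It specializes to $\varphi_\G$, so it equals $\varphi_\G$.

Put $U:=X\setminus\divi\varphi_\G$. Then $\G'$ is ordinary over $U\times\Spec k[\![s]\!]$. Its local systems $\Lambda_i$ have monodromy of order prime to $p$, so they are pulled back from $U$ (cf.~\cite[Exp.~XIII]{SGA1}). Its relative form $\theta$ then equals $\theta_\G$.

Now pull back by $s\mapsto s^p$. The torsor measuring the difference between $\G'$ and the constant family then has vanishing \emph{absolute} logarithmic differential. It is therefore trivial, in a unique way. We obtain an isomorphism of deformations over $U\times\Spec k[\![s]\!]$. It extends over the generic fiber by Lemma \ref{Luniq}, applied over an algebraic closure of $k(\!(s)\!)$. It extends over the remaining closed points by normality. By universality, the homomorphism was constant, which is a contradiction.

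Thus $R_\G$ is finite over $R$, and $r=3g-3$. A finite local homomorphism between regular local rings of equal dimension is flat. Both bounds in Step 2 are now equalities, which gives the rank.
\end{proof}

\subsection{Global structure of the moduli stack}

Recall that $\overline\HH$ is the normalization of $\M_{g,W}$ in the covering $\HH$ of irreducible local systems. By excellence, $\overline\HH_R:=\overline\HH\times_{\M_g}\Spec R$ is normal. So it is a disjoint union of spectra of normal local domains, each finite over $R$.

Let $\mathbf G(X)$ be the set of isomorphism classes of groups over $X$ which are either transverse $\mr{BT}_1$'s or irreducible \'etale groups. An \'etale group lifts uniquely to every deformation of $X$, and for it we put $R_\G:=R$.

\begin{prop}\label{Plocal}
If $X$ is Cartier-general, then taking generic fibers defines an isomorphism
\[\coprod_{\G\in\mathbf G(X)}\Spec R_\G\xrightarrow{\ \sim\ }\overline\HH_R .\]
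\end{prop}

\begin{proof}
The universal deformation over $R_\G$ algebraizes. Its geometric fibers in characteristic zero are irreducible. This follows from Lemma \ref{Lirr} in the transverse case, and from the surjectivity of specialization of fundamental groups in the \'etale case. Since $R_\G$ is normal, we obtain a finite morphism $\Spec R_\G\to\overline\HH_R$. For dimension reasons, its image is a connected component.

Consider $\OO_K$-points of $\Spec R_{\G_1}$ and $\Spec R_{\G_2}$ with the same image. They give two groups on one curve whose generic fibers are isomorphic after enlarging $K$. By Lemma \ref{Lmodel}, the groups are isomorphic, so $\G_1=\G_2$ in $\mathbf G(X)$. In the \'etale case the two points clearly coincide. In the transverse case the isomorphism reduces to an element of $\mr{Aut}(\G_1)=\Fp^\times$. After rescaling, it is an isomorphism of deformations, so again the points coincide.

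Thus distinct $\G$'s give distinct components. Moreover, each morphism has degree one onto its image, as the generic characteristic is zero. By normality, it is an isomorphism onto that image. Finally, every component has a $\overline K_0$-point, so every component is reached by Theorem \ref{Text}.
\end{proof}

\begin{thm}\label{Tmod}
The stack $\overline\HH$ is smooth over $W$ at all points above $\M_g^{\mr{gen}}$. For $0\le e\le g-1$, the points with Euler number $e$ form an open and closed substack $\HH_e$ of $\overline\HH\times_{\M_g}\M_g^{\mr{gen}}$, which is finite and faithfully flat over $\M_g^{\mr{gen}}$. This projection is \'etale if $e=0$, and its differential has constant rank $2g-2-2e$ if $e>0$.
\end{thm}

\begin{proof}
Smoothness, flatness, and the assertions on differentials follow from Propositions \ref{Pring} and \ref{Plocal}.

Next, consider a $k$-point, with complete local ring $R_\G$. Groups on the universal curve whose generic fiber represents the tautological point of $\HH$ form a functor locally of finite presentation. By Artin approximation (cf.~\cite{Art}), there is such a group over an \'etale neighborhood, restricting to $\G$ at the point. Being \'etale, or a transverse $\mr{BT}_1$ of given degree, is an open condition on the special fiber. Hence the Euler number is locally constant.

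Since $\M_g^{\mr{gen}}$ is irreducible, it remains to show that each $\HH_e$ is nonempty. For $e=0$, take an \'etale local system whose monodromy is the subgroup of order $p+1$ of $\mathbb F_{p^2}^\times\subset\mr{GL}_2(\Fp)$.

Let $e>0$. By Propositions \ref{Pknown} and \ref{Pclass}, some curve of genus $e+1$ carries a transverse $\mr{BT}_1$ of degree $e$. Attach $g-1-e$ ordinary elliptic curves at distinct ordinary points. On each of them, use a nonzero logarithmic invariant form to define an ordinary group by \eqref{Etriple}. All fibers at the nodes are isomorphic to $\mu_p\times\mathbb Z/p$. So the groups glue to a $\mr{BT}_1$ on a stable curve of genus $g$.

Start with a first-order deformation of this curve which smooths every node, and apply Proposition \ref{Plift} repeatedly. After algebraization, we obtain a deformation of the pair over $k[\![s]\!]$ with smooth generic curve. The zero scheme of the Hasse invariant is \'etale over $k[\![s]\!]$. So the geometric generic fiber is transverse of degree $e$.

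By the flatness in Proposition \ref{Pring}, this pair deforms further to one whose curve is generic, hence Cartier-general. Spreading out over a $k$-variety and specializing to a general closed point, we find a $k$-point of $\HH_e$.
\end{proof}

\subsection{Local systems with a given differential}

\begin{thm}\label{Tcount}
Let $\X/\OO_K$ have Cartier-general special fiber $X$, and let $\varphi$ be a logarithmic differential on $X$ of type $e\ge1$. The number of irreducible local systems on $\X_{\overline K}$ whose reduction is transverse with differential $\varphi$ is a positive multiple of $(p-1)^{2g}p^{\,g-1+2e}$. It equals this number if $\varphi$ is ordinary.
\end{thm}

\begin{proof}
Put $n:=g-1+2e$. By Proposition \ref{Pclass}, there are $(p-1)^{2g}$ transverse groups $\G$ with $\varphi_\G=\varphi$. By Proposition \ref{Plocal} and the \'etaleness of $\HH$, each of them is the reduction of exactly $\mr{rank}_R(R_\G)$ local systems. We compute this rank modulo $p$.

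The tangent map has corank $n$. So we can choose coordinates $(t',t'')$ on $R/p$ and $(t',s)$ on $R_\G/p$, where $t''$ and $s$ consist of $n$ variables each, and $t''$ has no linear term in $(t',s)$. The rank of the differential is constant on the smooth stack $\HH_e$. Hence $\partial t''_i/\partial s_j=0$, that is,
\[t''=f(t',s_1^p,\dots,s_n^p)\]
for a tuple $f$ of power series. The rank of $R_\G$ is $p^n$ times the length of $k[\![z_1,\dots,z_n]\!]/(f(0,z))$. It equals $p^n$ if the linear part $\ell$ of $f(0,z)$ is surjective.

Take the covering $X=U_1\cup U_2$ from the proof of Proposition \ref{Plift}, and a vector field $v$ on $U_1\cap U_2$. Put $w:=\varphi v^p$, so that $\theta_\G(w)=\theta_\G(v)^p$. Over $k[\sigma]/(\sigma^{p+1})$, pull-back by $\mr{id}+\sigma^pw$ changes the constant group by the torsor
\[y^p=1+\sigma^p\theta_\G(w)=(1+\sigma\,\theta_\G(v))^p .\]
On the $\Fp^\times$-covering which trivializes $\Lambda$, this torsor has a section congruent to $1$ modulo $\sigma$. Such sections form a torsor under an abelian group killed by $p$, so one of them is $\Fp^\times$-invariant.

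The constant groups on $U_1$ and $U_2$ therefore glue along $\mr{id}+\sigma^pw$. This gives a point of $R_\G$ with values in $k[\sigma]/(\sigma^{p+1})$ at which $(t',t'')=\sigma^p[w]$, where $[w]\in H^1(X,\T)$. At this point, $t''=\ell(s_1^p,\dots,s_n^p)$. So the image of $\ell$ contains the $t''$-component of $[w]$. If $\varphi$ is ordinary, then every class in $H^1(X,\T)$ has the form $[w]$, and $\ell$ is surjective.
\end{proof}

\begin{cor}\label{Cmax}
In the situation of Theorem \ref{Text}, $e(\LL)=g-1$ if and only if the Dieudonn\'e module of the reduction of $\LL$, with its Hodge filtration, is an oper. The resulting $\mr{PGL}_2$-opers are exactly the nilpotent admissible opers on $X$.
\end{cor}

\begin{proof}
In the \'etale case, the Hodge filtration is trivial and $e(\LL)=0$. In the transverse case, the oper condition says that $\kappa$ has no zero. By Proposition \ref{Pzero} (iv), this means $e(\LL)=g-1$. The differentials of type $g-1$ are those with only double zeros, and all of them occur by Theorem \ref{Tcount}. Now apply Propositions \ref{Pzero} (i) and \ref{Pknown} (i).
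\end{proof}

\begin{cor}\label{Creal}
Let $k=\overline{\mathbb F}_p$, fix $\overline K_0\hookrightarrow\mathbb C$, and let $X$ be Cartier-general. Every irreducible $\rho:\pi_1(\Sigma_g)\to\mr{GL}_2(\Fp)$ is, for a suitable marking, the monodromy of a group over some lifting of $X$ to $W$.
\end{cor}

\begin{proof}
The mapping class group orbits of conjugacy classes of such representations correspond to the geometric connected components of $\HH$. Each component surjects onto $\M_g$. By Proposition \ref{Plocal}, the component of $\rho$ therefore contains a $\overline K_0$-point of some $\Spec R_\G[1/p]$.

Since $R_\G$ is a power series ring over $W$, this scheme is geometrically connected over $K_0$, and $R_\G$ has a $W$-point. The universal pair at that point lies in the component of $\rho$.
\end{proof}

\end{document}
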